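\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\fR}{\mathfrak R}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

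\title{\bfseries The number and the weights of strong eigenforms\\ modulo prime powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be an odd prime and $N$ a level prime to $p$. We prove that the eigenforms of level $N$ and all weights have $p^{2m+o(m)}$ Hecke eigensystems modulo $p^m$, away from $Np$. Each of these lifts to an eigenform of level $N$ and weight at most $p^{Cm2^{\log^*m}}$, where $\log^*$ is the iterated logarithm. For $p\equiv1\pmod4$, some eigensystems have no such lift of weight below $p^{4m/3-o(m)}$. This gives a negative answer to Rustom's question whether weight $O(p^m)$ always suffices. No hypothesis is made on the residual Galois representations.
\end{abstract}

\tableofcontents

\part{General theory}

\section{Introduction and main results}

\subsection{The problem}

A Hecke eigensystem modulo $p^m$ is \emph{strong} if it is the reduction of the eigensystem of an eigenform in characteristic zero. Fix the level and let the weight vary. We want to know how many strong eigensystems there are, and how large a weight is needed to see them all.

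For $m=1$ their number is finite \cite{Jo}. Kiming, Rustom and Wiese \cite{KRW} conjectured finiteness for every $m$, or equivalently the existence of a \emph{strong weight bound}. Using an argument of Calegari based on \cite{CE}, they showed for $p\ge5$ that a strong eigenform modulo $p^m$ is the reduction of a modular form of bounded weight. That form need not be an eigenform. A single weight can carry infinitely many eigenforms modulo $p^2$, so this result does not bound the number of strong ones.

Rustom \cite{Ru} recently classified the strong eigensystems of level one modulo $2^8$, $3^4$, $5^3$ and $7^2$, using Dickson invariants and modular symbols. He also found the least strong weight bounds for these moduli. They are small multiples of the modulus, which led him to the following question.

\begin{question}[{\cite[\S8]{Ru}}]\label{q}
For each prime $p$, is the least strong weight bound in level one $O(p^m)$ as $m\to\infty$?
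\end{question}

We treat all odd $p$, all $N$ and all $m$. We find the exact exponential growth rate of the number of strong eigensystems, prove a strong weight bound of explicit shape, and answer Question~\ref{q}.

The method is to restrict Berger's connection \cite{Be} on the $(\varphi,\Gamma)$-module of a Galois representation to a small annulus. For an eigenform, the exponents of this differential equation are integers. We show that the weight and the exponent serve as approximate coordinates on the space of eigensystems, and that suitable integer values of these coordinates give eigenforms. The exponent is not an analytic function, because of small divisors. It can, however, be approximated modulo $p^m$ in about $\log^*m$ steps, and each step at most doubles the degree of the coordinate map.

Several tools are borrowed. The iteration is a $p$-adic form of Eliasson's almost reducibility scheme \cite{El}, with all nonresonant terms removed at once as in \cite{HY}. It starts from the bounds of Dwork and Robba \cite{DR} and from Dwork's construction \cite{Dw} of the Christol--Mebkhout exponents. Lemma~\ref{bounded}(1) is a version of the argument of Calegari and Emerton \cite{CE}. The global results we use are stated in Section~2.

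\subsection{Congruence conventions}

Throughout, $p$ is odd, $p\nmid N$, and $|p|=1/p$. An \emph{eigenform} is a normalized cuspidal eigenform on $\Gamma_1(N)$ of weight at least $2$, with coefficients in $\overline\Q_p$. Two eigenforms $f,g$ are \emph{congruent modulo $p^m$} if
\[ a_n(f)-a_n(g)\in p^m\overline\Z_p\qquad((n,Np)=1). \]
This is the literal convention of \cite{Ru}. The valuative convention of \cite{KRW} lies between the literal ones for $m-1$ and $m$, so our results hold for it as well.

Let $\mathsf N(m)$ be the number of congruence classes of eigenforms modulo $p^m$. Let $B(m)$ be the least integer such that every class contains an eigenform of weight at most $B(m)$. For $N=1$, this is the literal version of the bound $B^{(p)}(1,p,m)$ of \cite{Ru}. Let $\log^*m$ be the number of times one must apply $\log$ to $m$ to reach a number at most $1$, and put
\[ \omega(m):=2^{\log^*m}. \]
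This function grows more slowly than every iterate of $\log$.

\subsection{Main results}

In the following statements $m\ge2$, and $C$ depends only on $N$ and $p$.

\begin{theorem}[Number of strong eigensystems]\label{main1}
We have
\[ m^{-C}p^{2m}\le\mathsf N(m)\le m^{C\omega(m)}p^{2m}. \]
In particular, $\mathsf N(m)=p^{2m+o(m)}$.
\end{theorem}

\begin{theorem}[Strong weight bound]\label{main2}
We have $B(m)\le p^{Cm\,\omega(m)}$.
\end{theorem}

\begin{theorem}[Failure of the linear bound]\label{main3}
If $p\equiv1\pmod4$, then $B(m)\ge m^{-C}p^{4m/3}$.
\end{theorem}

Theorem~\ref{main3} shows that the answer to Question~\ref{q} is no, already for $p=5$. Either upper bound contains, for odd $p$, the finiteness statement of \cite[Conjecture~3]{KRW}. We make no claim about $p=2$ or about the coefficients at primes dividing $Np$, and we do not compute $C$.

\section{Modular forms and Hecke algebras}

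Analytic spaces are reduced and defined over finite extensions of $\Q_p$, which we enlarge freely. A \emph{point} is a Berkovich point over $\C_p$. It is \emph{rigid} if it is $\C_p$-valued, and \emph{algebraic} if it is $\overline\Q_p$-valued. We write $G_p$ for the absolute Galois group of $\Q_p$. The cyclotomic character $\chi$ has Sen weight $1$.

\subsection{The Hecke surface}

Let $\T$ be the completed $\Z_p$-algebra generated by the $T_n$, $(n,Np)=1$, acting on modular forms of level $N$ and all weights. Its generic fibre $\cX$ is closed in a finite union of open polydiscs. Choose topological generators $t_1,\dots,t_r$ of $\T$. Two eigenforms are congruent modulo $p^m$ exactly when $\max_i|t_i(f)-t_i(g)|\le p^{-m}$.

A point $x$ has a Galois representation $\rho_x$, and we put $V_x:=\rho_x|_{G_p}$. We normalize so that an eigenform of weight $k+1$ gives a crystalline representation with Sen weights $0,-k$. Let $\cX^0\subset\cX$ be the locus where $0$ is a Sen weight, and write $-\lambda$ for the other weight. Let $\cS$ be the normalization of $\cX^0$.

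\begin{lemma}\label{surface}
The space $\cX^0$ has pure dimension $2$, and the fibres of $\lambda$ are curves. At a non-CM eigenform $f$, the space $\cX^0$ is smooth, and its tangent space injects into $H^1(G_p,\ad V_f)/H^1_g$.
\end{lemma}

\begin{proof}
Every component of $\cX$ has dimension at least $3$, by the infinite fern \cite[\S2]{Em2}. Classical points are Zariski dense in $\operatorname{Spec}\T$, and the reducible and CM loci of $\cX$ have dimension at most $2$. So every component contains non-CM eigenforms $f$ of infinitely many weights.

For such $f$, Newton and Thorne \cite{NT} prove $H^1_f(\Q,\ad\rho_f)=0$. By purity, $H^1_f=H^1_g$ at $p$ and $H^1_f=H^1$ at the other primes. Hence the tangent space of $\cX$ injects into $H^1(G_p,\ad V_f)/H^1_g$, which has dimension $3$. Thus $\cX$ has pure dimension $3$ and is smooth at $f$.

Cyclotomic twisting preserves the components and translates both Sen weights. So $\cX^0$ is a hypersurface, smooth at $f$. If $\lambda$ were constant on a component of $\cX^0$, the square of the difference of the Sen weights would be constant on a component of $\cX$, which is false.
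\end{proof}

\begin{lemma}\label{framing}
Near a rigid point $x\in\cS$ with $\lambda(x)\in\Z_p$, the pseudocharacter of $G_p$ is the trace of a family of representations.
\end{lemma}

\begin{proof}
This is standard if $\rho_x$ is irreducible. Otherwise $x$ is algebraic and $\rho_x=\chi_1\oplus\chi_2$, with $\phi=\chi_1/\chi_2$ odd. If $\phi|_{G_p}\ne1$, one of the groups $H^1(G_p,\phi^{\pm1})$ is a line. If $\phi|_{G_p}=1$, then $\phi$ has finite order, and the global group $H^1(G_{\Q,Np},\phi)$ is a line by class field theory.

For the group in question, the pseudocharacter over the local ring of $x$ comes from a generalized matrix algebra whose off-diagonal entries are fractional ideals. The number of generators of each ideal is bounded by the dimension of the corresponding $H^1$ \cite[\S\S1.4--1.5]{BC2}. So one of them is principal, and the algebra can be conjugated into a matrix algebra over the local ring.
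\end{proof}

\subsection{Completed cohomology}

Let $\widetilde H$ be the completed $H^1$ of modular curves of tame level $N$. For an absolutely irreducible two-dimensional $V$, let $\Pi(V)$ be the associated Banach representation of $\GL_2(\Q_p)$ \cite{CDP}. We use four known results.

\begin{enumerate}
\item[(P1)] Let $x\in\cX$ be algebraic with $\rho_x$ irreducible. If $V_x$ is irreducible, then $\widetilde H[x]$ contains $\Pi(V_x)$. Otherwise it contains a constituent of a continuous principal series attached to the two characters of $V_x$. See \cite[Corollary~6.3.6]{Pa} and \cite{PT}.

\item[(P2)] If $V$ is irreducible and crystalline with distinct weights, then $\Pi(V)$ contains an algebraic representation of $\GL_2(\Z_p)$ \cite{BB,CDP}. By (P1) and \cite{Em1}, an algebraic $x\in\cX^0$ with $\lambda(x)=k\ge1$ and $V_x$ irreducible and crystalline is therefore an eigenform of level $N$ and weight $k+1$.

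\item[(P3)] If $V$ is irreducible and trianguline, the locally analytic vectors of $\Pi(V)$ contain a constituent of a principal series attached to the parameters of $V$ \cite{Co,LXZ}. By (P1), every algebraic $x$ with $\rho_x$ irreducible and $V_x$ trianguline then lies on the eigenvariety of \cite{Em1}. Its weight there is determined by the Sen weights up to countably many choices. So only countably many such $x$ have given Sen weights.

\item[(P4)] Fix a residual pseudocharacter of $G_p$ and a determinant, with pseudodeformation ring $R$. The projective generator $P$ of the corresponding block is a finitely generated $R[[\GL_2(\Z_p)]]$-module. For an absolutely irreducible point $V$ of $R$, the Banach dual of the fibre of $P$ at $V$ is nonzero of finite length, and all its constituents are $\Pi(V)$. See \cite[Theorem~1.3 and \S6]{PT}.
\end{enumerate}

Let $\fR$ be the analytic space of continuous homomorphisms $G_p\to\GL_2$. Let $\fC\subset\fR$ be the closure of the set of crystalline algebraic points with Sen weights $0,-k$, for all $k\ge1$. On the irreducible locus, $\fR$ is a $\mathrm{PGL}_2$-torsor over the space of pseudocharacters. There, membership in $\fC$ depends only on the trace, and means that the trace is a limit of the traces of such crystalline points.

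Let $\fa_r$ be the augmentation ideal of $\Z_p[K_r]$, where $K_r=1+p^rM_2(\Z_p)$. A unitary Banach representation has \emph{property $(A_r)$} if it has a vector $v\ne0$ such that $\sum_{s\ge0}p^{-s}\fa_r^sv$ is bounded. Algebraic vectors give $(A_1)$. Every nonzero admissible representation has locally analytic vectors, so it has $(A_r)$ for some $r$.

\begin{lemma}\label{bounded}
\begin{enumerate}
\item[(1)] The algebraic $x\in\cX$ for which $\widetilde H[x]$ has $(A_r)$ lie in an affinoid depending only on $r$.
\item[(2)] If $V\in\fC$ is algebraic and irreducible, then $\Pi(V)$ has $(A_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a vector of maximal norm in $\sum p^{-s}\fa_r^sv$ and scale it to norm $1$. It is fixed by $K_r$ modulo $p$. The $K_r$-invariants of completed cohomology modulo $p$ form a finite module, which is killed by an open ideal $J\subset\T$. Hence $|T(x)|\le1/p$ for all $T\in J$.

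(2) Write $V=\lim V_i$, where $V_i$ has determinant $\det V$ and is the twist of an irreducible crystalline representation by a character congruent to $1$ modulo $p$. By (P2), $\Pi(V_i)$ contains a nonzero finitely generated lattice $L_i$ with $\fa_1L_i\subset pL_i$. View its elements as functionals on $P$. Choose one of maximal norm and scale it to a functional $f_i$ of norm $1$. Then $|f_i(\fa_1^sP)|\le p^{-s}$, and $R$ acts on $f_i$ through $V_i$.

Each $f_i$ attains its norm on one of finitely many fixed generators of $P$ over $R[[K_1]]$. So the ultralimit of the $f_i$, with values in a metric ultrapower of $\C_p$, is nonzero. It satisfies the same bounds and factors through the fibre at $V$. Compose it with a suitable bounded linear form onto the coefficient field of $V$. This gives $(A_1)$ for the dual of that fibre, and hence for one of its constituents.
\end{proof}

Call an algebraic $V$ with Sen weights $0,-\lambda$ \emph{generic} if it is not trianguline, is not induced from the unramified quadratic extension of $\Q_p$, and has nonzero Sen operator. A generic $V$ is irreducible.

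\begin{lemma}\label{generic}
Let $Z$ be an irreducible component of a fibre of $\lambda$ over $\Z_p$. Then $V_x$ is generic for all but countably many algebraic $x\in Z$.
\end{lemma}

\begin{proof}
Only countably many $x\in Z$ have $\rho_x$ reducible or, by (P3), $V_x$ trianguline. The determinant and the Sen weights are constant on $Z$. With these fixed, only countably many irreducible $V$ are induced as above or have zero Sen operator. If one such $V$ occurred at uncountably many points, then $V_x\simeq V$ on all of $Z$. By (P1) and Lemma~\ref{bounded}(1), $Z$ would lie in an affinoid. This is impossible for a closed curve in an open polydisc.
\end{proof}

\section{Differential operators on an annulus}

\subsection{The iteration}

Let $Y$ be an affinoid with its supremum norm, and put $\delta=z\,d/dz$. For a series $F=\sum_{i\in\Z}F_iz^i$ with $F_i\in M_2(\mathcal O(Y))$, put $\|F\|_w=\sup\|F_i\|p^{w|i|}$. This is the norm on the annulus $p^{-w}\le|z|\le p^w$, which we say has \emph{width} $w$.

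\begin{definition}
Let $\ell\ge100$ be an integer and $4/\ell\le w\le1$. An operator $\delta+A+F$ has \emph{precision $\ell$ on width $w$} if $A$ is independent of $z$ and
\[ \|A\|\le p^\ell,\qquad\|F\|_w\le p^{-100\ell}. \]
We put $\kappa:=(\tr A)^2-4\det A$, and write $\tau$ for the constant term of $\tr(A+F)$.
\end{definition}

Fix such an operator and $c\in\Z_p$, and put $Y':=\{|\kappa-c|\le p^{-10\ell}\}\subset Y$. Distinct squares of size at most $p^{4\ell}$ are at $p$-adic distance at least $p^{-4\ell}$. So at most one integer $1\le n\le p^\ell$ satisfies $|c-n^2|\le p^{-10\ell}$.

If there is one, we call $c$ \emph{resonant at $n$}. On $Y'$ there is then an analytic square root $\sqrt\kappa$ close to $n$. Let $\alpha_1,\alpha_2$ be the eigenvalues of $A$, with $\alpha_1-\alpha_2=\sqrt\kappa$. The corresponding projectors $P_1,P_2$ have norm at most $p^{2\ell}$. Put
\[ \Lambda:=z^{-n}P_1+P_2,\qquad\Phi(\kappa):=(\sqrt\kappa-n)^2. \]
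If there is none, put $n=0$, $\Lambda=1$ and $\Phi(\kappa)=\kappa$. In both cases $\Phi$ is $1$-Lipschitz.

\begin{lemma}[One step]\label{step}
Let $\ell'\ge100\ell$ be an integer, with $\ell'\le p^{\ell/2}$ if $n=0$ and $\ell'\le p^{3\ell/2}$ if $n>0$. Over $Y'$ there is a change of basis $(1+H)\Lambda$, with $\|H\|_w\le p^{-86\ell}$, giving an operator $\delta+A'+F'$ of precision $\ell'$ on width $w-1/\ell$. Moreover $\tau'=\tau-n$ and $\|A'-(A-nP_1)\|\le p^{-86\ell}$. In particular, the characteristic polynomials of $A'$ and $A-nP_1$ agree modulo $p^{80\ell}$, and
\begin{equation}\label{kappa}
\|\kappa'-\Phi(\kappa)\|\le p^{-80\ell}.
\end{equation}
The construction commutes with pullback in $Y$.
\end{lemma}

\begin{proof}
Put $I=p^\ell$ if $n=0$ and $I=p^{2\ell}$ otherwise. On $Y'$ we have $|i^2-\kappa|\ge p^{-10\ell}$ whenever $0<|i|\le I$ and $|i|\ne n$. The operator $a=\ad A$ satisfies $a^3=\kappa a$. For these $i$,
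\begin{equation}\label{inverse}
(i+a)^{-1}=\frac{i^2-\kappa-ia+a^2}{i(i^2-\kappa)}
\end{equation}
therefore has norm at most $p^{14\ell}$.

Define a projector $\pi$ on series as follows. If $n=0$, it keeps the terms with $0<|i|\le I$. If $n>0$, it keeps all terms $P_bF_iP_{b'}z^i$ with $|i|\le I$, except for
\[ P_1F_0P_1,\qquad P_2F_0P_2,\qquad P_2F_nP_1z^n,\qquad P_1F_{-n}P_2z^{-n}. \]
On the kept terms with $i\in\{0,\pm n\}$, the operator $\delta+a$ is a scalar of absolute value $|n|$. Thus $\pi$ and $(\delta+a)^{-1}\pi$ have norm at most $p^{14\ell}$.

For a series $Z$, put $H=-(\delta+a)^{-1}\pi Z$ and $F^*=(1-\pi)Z$. The map
\[ Z\longmapsto F+FH-HF^* \]
is a contraction of the ball $\|Z\|_w\le p^{-100\ell}$. At its fixed point,
\[ (\delta+A+F)(1+H)=(1+H)(\delta+A+F^*). \]

Conjugation by $\Lambda$ replaces $A$ by $A-nP_1$. It turns the terms of $F^*$ with $|i|\le I$ into constants, which we add to obtain $A'$. On width $w-1/\ell$, the remaining terms have norm at most $p^{-I/\ell}$ if $n=0$, and at most $p^{2n-I/\ell}$ if $n>0$. Both bounds are at most $p^{-100\ell'}$. Finally, $\delta\log\det(1+H)$ has no constant term and $\det\Lambda=z^{-n}$, so $\tau'=\tau-n$.
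\end{proof}

Choosing centres $c_0,c_1,\dots$ and precisions $\ell_0=\ell,\ell_1,\dots$, we obtain affinoids $Y=Y_0\supset Y_1\supset\cdots$, with data $A_j,\kappa_j,\tau_j$ on $Y_j$. All widths are at least $w/2$. If only finitely many steps are resonant, the changes of basis converge over $\bigcap Y_j$, and the operator becomes $\delta+A_\infty$.

A point $x\in Y_j$ is \emph{integral at stage $j$} if the eigenvalues of $A_j(x)$ lie within $p^{-40\ell_j}$ of $\Z_p$. We can then \emph{follow $x$}, by choosing $c_j$ with $|\kappa_j(x)-c_j|\le p^{-40\ell_j}$. We call $x$ \emph{integral} if it is integral at every stage when we follow it with the \emph{standard precisions}:
\[ \ell_{j+1}=100\ell_j\ \text{ after a nonresonant step},\qquad \ell_{j+1}=\lfloor p^{3\ell_j/2}\rfloor\ \text{ after a resonant step}. \]

\begin{lemma}\label{index}
Let $s=\sum s_iz^i\ne0$ be killed by an operator of precision $\ell$ over a field. If the term of index $i$ is dominant at some radius, then $-i$ lies within $p^{-49\ell}$ of an eigenvalue of $A$.
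\end{lemma}

\begin{proof}
We have $|(i+A)s_i|\le p^{-100\ell}|s_i|$, so $|\det(i+A)|\le p^{-99\ell}$.
\end{proof}

\subsection{Propagation along curves}

On a smooth curve, a short open segment ending at a non-rigid point has finite length. It is the skeleton of an open annulus, or of an increasing union of annuli if the point has type $4$. We call this set the \emph{annulus of the segment}.

\begin{lemma}\label{rigid}
Suppose that $\tau$ is constant on $Y$, and follow an integral point $x$.
\begin{enumerate}
\item[(1)] Every point of $\bigcap Y_j$ is integral.
\item[(2)] Suppose that $Y$ is a smooth curve and $x$ is not rigid. Then $\bigcap Y_j$ contains the annulus of every short segment of $Y$ ending at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) At a point of $Y_{j+2}$, the trace and discriminant of $A_{j+1}$ agree with their values at $x$ to within $p^{-10\ell_{j+1}}$. So its eigenvalues lie within $p^{-5\ell_{j+1}}$ of $\Z_p$. By Lemma~\ref{step}, those of $A_j$ lie within $p^{-40\ell_j}$ of $\Z_p$.

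(2) Parametrize a closed initial part of the segment by logarithmic radius $s\in[0,s_0]$, with $x$ at $0$. Put $f_j=\log_p|\kappa_j-c_j|$. Inductively, $f_j$ is convex on an interval $[0,s_j]$, and $f_j(0)\le-40\ell_j$. Let $[0,s_{j+1}]$ be the interval where $f_j\le-10\ell_j$. By the maximum principle, the annulus over it lies in $Y_{j+1}$. We must show that $s_j=s_0$ for all $j$.

Suppose $s_{j+1}<s_j$. Then $f_j(s_{j+1})=-10\ell_j$, and the left slope $\sigma_j$ of $f_j$ there is positive. By \eqref{kappa}, the function $\kappa_{j+1}-c_{j+1}$ differs from $\Phi(\kappa_j)-\Phi(c_j)$ by at most $p^{-40\ell_j}$. The latter function is either $\kappa_j-c_j$, or of the form $y(y+b)$ with $b$ constant and $|y|=|\kappa_j-c_j|/|n|$.

In both cases, just to the left of $s_{j+1}$, the function $f_{j+1}$ is at least $-21\ell_j$ and has slope at most $2\sigma_j$. Hence $s_{j+2}<s_{j+1}$, and $\sigma_{j+1}\le2\sigma_j$ by convexity. For every $i\ge j$ we obtain
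\[ 30\ell_i\le f_i(s_{i+1})-f_i(0)\le2^{i-j}\sigma_js_0. \]
This contradicts $\ell_i\ge100^i$.
\end{proof}

\subsection{Finite maps}

Suppose now that $Y$ has pure dimension $2$ and carries a function $\lambda$ whose fibres are curves. The operator is \emph{finite of degree $\mu$} if $(\lambda,\kappa)$ is a finite map of degree $\mu$ from $Y$ onto a product of two closed discs. The discs are required to have centres in $\Z_p$ and radii among $1,p^{-1},p^{-2},\dots$, the second radius being at least $p^{-10\ell}$. We measure distances in $Y$ by a fixed finite set of power-bounded affinoid generators.

\begin{lemma}\label{finite}
\begin{enumerate}
\item[(1)] Follow an integral rigid point $x$ with $\lambda(x)\in\Z_p$. Suppose that $\bigcap Y_j$ contains no Shilov boundary point of the fibre of $\lambda$ through $x$. Then, for some $j$, the operator of stage $j$ is finite on an affinoid neighbourhood of $x$.
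\item[(2)] Suppose that the operator is finite of degree $\mu_0$. Then on every nonempty $Y_j$, $j\ge1$, the operator of stage $j$ is finite of degree $\mu_j\le2^j\mu_0$, and its second disc has radius at least $p^{-20\ell_{j-1}}$.
\item[(3)] In \textup{(2)}, rescale the target to the unit bidisc. If $y,y'$ are rigid points of the bidisc at distance $\varepsilon$, every point over $y$ is within $\varepsilon^{1/\mu_j}$ of a point over $y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use that finiteness of a map to a bidisc, and its degree, can be read off from the canonical reductions over $\C_p$ \cite[\S\S5.3, 6.3]{BGR}.

(1) The points of $Y$ whose reduction is not a closed point form a compact set, which meets the fibre in its Shilov boundary. For large $j$ and a small disc $\mathbf D$ about $\lambda(x)$, the affinoid $Y^*=Y_{j+1}\cap\lambda^{-1}(\mathbf D)$ misses this set. So $Y^*$ lies in finitely many residue classes of $Y$. By \eqref{kappa}, each function $(\kappa_i-c_i)/p^{10\ell_i}$ with $i<j$ takes at most two residue values on $Y^*$. Apart from the rescaled $\lambda$ and $\kappa_j$, all affinoid generators of $Y^*$ thus have reductions algebraic over $\mathbf F_p$. This proves finiteness.

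(2) The map $(\lambda,\Phi(\kappa_j))$ is finite of degree at most $2\mu_j$ from $Y_{j+1}$ onto a bidisc whose second radius is at least $p^{-20\ell_j}$. By \eqref{kappa}, the map $(\lambda,\kappa_{j+1})$ has the same reduction.

(3) Let $x$ lie over $y$. A sufficiently general linear combination of the generators gives a function $g$ of norm at most $1$, with $g(x)=0$, such that $|g(x')|$ is the distance from $x$ to $x'$ for each $x'$ over $y'$. The norm of $g$ to the bidisc is bounded by $1$ and vanishes at $y$. Its value at $y'$ is therefore at most $\varepsilon$, and is a product of $\mu_j$ values $g(x')$.
\end{proof}

\section{Crystalline representations}

\subsection{The connection}

Let $V$ be a family of two-dimensional representations of $G_p$ over an affinoid $Y$. Let $D$ be its $(\varphi,\Gamma)$-module over the Robba ring in the variable $X$, and put $\cE=\End^0D$ and $t=\log(1+X)$. Let $\Delta$ be the torsion subgroup of $\Gamma$, let $\gamma$ generate its pro-$p$ part, and let $\nabla$ be the action of its Lie algebra, so that $\nabla=t\,d/dt$ on functions.

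Choose a large integer $n_0$ and put
\[ u_0=\frac1{p^{n_0-1}(p-1)},\qquad e=\frac{p^{n_0}}{p-1}. \]
Fix a closed annulus $\cA$ inside $\frac23u_0<v_p(X)<u_0$. Put $\cA'=\varphi^{-1}(\cA)$, and let $\cU$ be the smallest annulus containing both. A constant multiple $z$ of $\prod_{\sigma\in\Delta}\sigma(X)$ identifies $\cA/\Delta$ with an annulus of some width $w\le1$. We allow ourselves to decrease $w$. On $\cA$, the function $t$ is a unit, and $\log_p|t|$ has slope $e$ as a function of $\log_p|z|$.

The module $M=D(\cA)^\Delta$ carries the connection $(z/\nabla z)\nabla$, which extends $\delta$ and which we also denote by $\delta$. We recall the following facts \cite{Be,KPX,Li}, valid when $n_0$ is large.

\begin{enumerate}
\item[(F1)] On a closed annulus, $\gamma^{p^r}-1$ is $\nabla$ times an invertible operator for large $r$. In particular, $\nabla$ is a multiple of $\gamma-1$.

\item[(F2)] For $D$, $tD$, $\cE$ and $t\cE$, the operator $\gamma-1$ is invertible on the kernel of $\psi$, over every closed annulus in $v_p(X)\le pu_0$ \cite[Theorem~3.1.1 and its proof]{KPX}. Thus $\varphi$ identifies the $\Gamma$-cohomology on $\cA$ with that on $\cA'$.

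\item[(F3)] At an algebraic point, the $(\varphi,\Gamma)$-cohomology of these modules and of their unramified twists is the $\Gamma$-cohomology of the two-term complex $\varphi-1$ from sections on $\cU$ to sections on $\cA'$. Indeed, (F2) reduces to the half-open annulus beginning with $\cA$, and Mayer--Vietoris then reduces to $\cU$. This cohomology is finite-dimensional, has Euler characteristic equal to minus the rank, and satisfies Tate duality, with trace given by $f\mapsto\res f\,dt$. In particular, the differentials of the Herr complex of Banach spaces have closed image.

\item[(F4)] At an algebraic point, every element of $D^\Gamma$ is defined on $v_p(X)\le pu_0$, since $\psi$ is bijective on this finite-dimensional space. If $V$ is crystalline with Sen weights $0,-k$, then $D^\Gamma=D_{\rm cris}(V)$, and it contains a basis of $M$.
\end{enumerate}

\begin{definition}
A \emph{chart} is such a family, with $D$ free on $u_0/p^2\le v_p(X)\le pu_0$, together with a basis of $M$ in which $\delta$ has some precision $\ell_0$, subject to two conditions.
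\begin{enumerate}
\item[(a)] On inertia, $\det V=\chi^{-k_0}\langle\chi\rangle^{k_0-\lambda}$ for an integer $k_0$ and a function $\lambda$, where $\langle\chi\rangle$ is the pro-$p$ part of $\chi$. Moreover, $\tau+e\lambda$ is constant.
\item[(b)] At each algebraic point there is a constant $C$ such that $|(\gamma-1)v|\le C|\nabla v|$ for all local sections $v$ of $M$ and $\End M$ and all Gauss norms on $\cA$.
\end{enumerate}
The chart is \emph{finite} if its Sen weights are $0,-\lambda$ and its operator is finite.
\end{definition}

Pullback and Lemma~\ref{step} take charts to charts. At a point where $\lambda$ is an integer $k\equiv k_0\pmod{p-1}$, the determinant is crystalline. Then $\det M$ has a horizontal generator, so $\tau\in\Z$. By (F4) and Lemma~\ref{index},
\begin{equation}\label{crysint}
\text{a crystalline point of $Y_j$ with Sen weights $0,-k$ is integral at stage $j$.}
\end{equation}

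\begin{proposition}\label{chart}
Every $x\in\fC$ has an affinoid neighbourhood in $\fR$ which is a chart, and $x$ is integral in it.
\end{proposition}

\begin{proof}
Take a connected affinoid neighbourhood on which the modules are free, and a basis $e_1,e_2$ of $M$. The Dwork--Robba theorem \cite{DR} says that a connection of rank $d$ with a full set of solutions on the annulus satisfies $\|\binom\delta i\|\le Ci^{d-1}$ for $i\ge1$. Here $C$ depends only on a bound for the connection matrix. This applies uniformly at the crystalline points, so the same bounds hold at $x$.

\emph{The basis.} Work over the residue field of $x$. For $\zeta^{p^j}=1$, the operators $\zeta^*=\sum_i(\zeta-1)^i\binom\delta i$ define an action covering $z\mapsto\zeta z$ and commuting with $\delta$. The projectors $\pi_a=p^{-j}\sum_\zeta\zeta^{-a}\zeta^*$ have norm $p^{O(j)}$ and sum to $1$. So there are $a,b$ such that the matrix $S=(\pi_ae_1,\pi_be_2)$ has $|\det S|\ge1$ at $|z|=1$.

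On a slightly smaller annulus, $\det S$ has $O(j)$ zeros. Its zero set is stable under the $p^j$-th roots of unity, so it is empty for large $j$. Thus $S$, $S^{-1}$ and the new connection matrix have norm $p^{O(j)}$. The diagonal entries of this matrix involve only exponents divisible by $p^j$. The other two entries involve only exponents congruent to $n$ and $-n$ respectively, where $n\equiv a-b\pmod{p^j}$ and $|n|<p^j/2$.

If $|n|\ge j^2$, the nonconstant part has norm at most $p^{-cj^2}$ on a smaller annulus, for a fixed $c>0$. If $|n|<j^2$, multiply the second basis vector by $z^n$. The matrix then has norm $p^{O(j^2)}$ and is a series in $z^{p^j}$, so its nonconstant part has norm at most $p^{-cp^j}$ on a smaller annulus. We obtain precision $\lceil j^{3/2}\rceil$ in the first case and $j^3$ in the second, with strict inequalities. After approximating the basis, these inequalities hold on a neighbourhood of $x$.

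\emph{Condition (a).} The formula for $\det V$ holds near $x$ by continuity. The module $\det D$ has a generator on which $\nabla$ acts by $-\lambda$. Since $\delta\log t$ has constant term $e$, the function $\tau+e\lambda$ is locally constant.

\emph{Condition (b).} Put $\gamma_s=\sum_{i\le s}(\gamma z/z-1)^i\binom\delta i$ and $q=\|\gamma z/z-1\|<1$. By the Leibniz rule, the norm of $\gamma-\gamma_s$ is at most the largest of the numbers $|(\gamma-\gamma_s)v|$ and $q^s|\binom\delta iv|$, for $i\le s$ and $v$ in a basis. At crystalline points, $\gamma=\lim\gamma_s$ by Taylor's formula, and these numbers are $O(s^3q^s)$. For large $s$ they are therefore less than $p^{-2}$ at $x$, and hence near $x$. This gives
\[ |(\gamma-1)v|\le\max\bigl(p^{-2}|v|,\,C|\nabla v|\bigr). \]
Apply this repeatedly to $v'=(\gamma-1)v$ in the identity
\[ p^rv'=(\gamma^{p^r}-1)v-\sum_{i\ge2}\binom{p^r}i(\gamma-1)^{i-1}v'. \]
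Since $|\binom{p^r}i|p^{-2(i-1)}<p^{-r}$, (F1) gives $|v'|\le C'|\nabla v|$.

Finally, integrality at a given stage is a closed condition. Inductively, each $Y_j$ obtained by following $x$ is a neighbourhood of $x$, and \eqref{crysint} shows that $x$ is integral at stage $j$.
\end{proof}

\subsection{Construction of crystalline points}

\begin{lemma}\label{slope}
At an algebraic point of a chart, let $s\ne0$ be a section of $D$ on $v_p(X)\le pu_0$ with $\varphi s=as$. On $\cA$, the slopes of $\log_p|s|$ as a function of $\log_p|z|$ lie between
\[ \tfrac1p\,e\,v_p(a)-O(1)\qquad\text{and}\qquad\tfrac32\,e\,v_p(a)+O(1). \]
Here the norm comes from a fixed basis of $D$, and the constants depend only on the chart.
\end{lemma}

\begin{proof}
The function $f(u)=\log_p|s|$ of $u=v_p(X)$ is convex, and $f(u/p)=f(u)+v_p(a)+O(1)$. Compare its slope at $u\in(\frac23u_0,u_0)$ with the chords to $u/p$ and to $pu$, using $p^{n_0}(u_0-u_0/p)=1$.
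\end{proof}

\begin{lemma}\label{period}
Consider an algebraic point of a chart with Sen weights $0,-k$, where $k\ge1$ and $k\equiv k_0\pmod{p-1}$. Suppose that, near $|z|=1$, the connection on $M$ has a constant nilpotent matrix in some basis. Then $D^\Gamma$ contains an eigenvector of $\varphi$.
\end{lemma}

\begin{proof}
Pass to the direct limit as the width tends to $0$. The kernel and cokernel of $\nabla$ on $M$ then have the same dimension $h\ge1$. By (b), the kernel is $\Gamma$-invariant. The determinant gives a perfect $\Gamma$-equivariant pairing $\langle\,,\rangle$ between $t^kD$ and $D$. Each invariant section $s$ on $\cA$ defines a functional $v\mapsto\res\langle s,v\rangle\,dt/t$ on $H^1(\Gamma,D(\cA))$, which is nonzero if $s\ne0$. By (F1), this group is a quotient of the cokernel of $\nabla$. So $H^0$ and $H^1$ both have dimension $h$ on $\cA$, and by (F2) also on $\cA'$.

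Put $h^0=\dim D(\cU)^\Gamma$. By (F3), the group $H^1(\Gamma,D(\cU))$ has dimension $h^0+2$. It surjects onto $H^1(\Gamma,D(\cU)/t)$, which is nonzero because $0$ is a Sen weight. So the image of $H^1(\Gamma,tD(\cU))$ has dimension at most $h^0+1$.

A pair $(s,s')$ of invariant sections on $\cA$ and $\cA'$ defines on this image the functional
\[ tv\longmapsto\res_{\cA}\langle s,v\rangle\,dt-\res_{\cA'}\langle s',v\rangle\,dt. \]
If it vanishes, then $\langle s,v\rangle$ and $\langle s',v\rangle$ have the same Laurent expansion for every $v\in D(\cU)$. In that case $s$ and $s'$ extend to a single invariant section on $\cU$. Hence $2h-(h^0+1)\le h^0$, that is, $h^0\ge h$.

So $D(\cU)^\Gamma$ restricts bijectively to the invariants on $\cA$ and on $\cA'$, and $\varphi$ acts on it. An eigenvector extends to the Robba ring by its functional equation.
\end{proof}

\begin{proposition}[Crystalline approximation]\label{approx}
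In a finite chart, run the iteration with any choices up to a stage $J\ge1$, with $\ell_J$ sufficiently large in terms of the chart. Let $x\in Y_J$ be a rigid point, integral at stage $J$, with $\lambda(x)\in\Z_p$. Then within distance $p^{-\ell_J/\mu_J}$ of $x$ there is an irreducible crystalline algebraic point with Sen weights $0,-k$, where $1\le k<p^{31\ell_J}$.
\end{proposition}

\begin{proof}
Write $\ell=\ell_J$, and continue with $\ell_{j+1}=100\ell_j$. Choose integers
\[ k\in[p^{30\ell},2p^{30\ell}],\qquad\nu\in[p^{20\ell},2p^{20\ell}], \]
with $k\equiv k_0\pmod{p-1}$, such that modulo $p^{20\ell}$ we have $k\equiv\lambda(x)$ and $-\nu$ is congruent to an eigenvalue of $A_J(x)$. Define the integer $\nu'$ by $\nu+\nu'=-\tau_J|_{\lambda=k}$. Then $\nu'=ek-\nu+O(p^\ell)$.

Put $c_J=(\nu-\nu')^2$ and $c_{j+1}=\Phi(c_j)$. Each $c_j$ is $(\nu_j-\nu_j')^2$ for integers with $\nu_j+\nu_j'=-\tau_j$, and a resonance at $n$ adds $n$ to one of the two. Step $J$ changes them by at most $p^\ell$. Since $0<|\nu_{J+1}-\nu'_{J+1}|\le p^{31\ell}$ as real numbers, step $J+1$ is resonant and makes them equal. Afterwards $c_j=0$, and no step is resonant.

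By Lemma~\ref{finite}, there is a point $x_J$ within $p^{-19\ell/\mu_J}$ of $x$ with $(\lambda,\kappa_J)=(k,c_J)$. By \eqref{kappa} and the same lemma, we find successively points $x_{j+1}$ with $(\lambda,\kappa_{j+1})=(k,c_{j+1})$, each within $p^{-60\ell_j/\mu_{j+1}}$ of $x_j$. The degrees $\mu_j$ are eventually constant. So the $x_j$ have bounded degree over $\Q_p$, and they converge to an algebraic point $x'\in\bigcap Y_j$ at the required distance from $x$. The matrix $A_\infty(x')$ is an integer scalar plus a nilpotent matrix. After multiplying the basis by a power of $z$, Lemma~\ref{period} applies.

Let $s\ne0$ be any horizontal section of $M$ at $x'$. In the basis of stage $J+1$, and after scaling, $\log_p|s|=O(p^{31\ell})$ on width $w/2$. By convexity, its dominant indices on width $w/4$ are $O(p^{31\ell})$. By Lemma~\ref{index}, they are congruent modulo $p^{500\ell}$ to $\nu_{J+1}$ or $\nu'_{J+1}$, and hence equal to one of these. The change of basis up to stage $J+1$ alters $\log_p|s|$ by $O(p^\ell)$. Therefore, on an interval of length at least $w/4$, the average slope of $\log_p|s|$ in the original basis is
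\begin{equation}\label{two}
\nu+O(p^\ell)\qquad\text{or}\qquad ek-\nu+O(p^\ell).
\end{equation}

Take $s$ to be the eigenvector of Lemma~\ref{period}. Write $s=t^is_0$, where $s_0$ generates a saturated submodule of rank one. Its Sen weight is $-i$, so $i\in\{0,k\}$. Its Frobenius eigenvalue has nonnegative valuation because $D$ is \'etale. If $i=k$, Lemma~\ref{slope} applied to $s_0$ shows that $s$ has slopes at least $ek-O(1)$, contrary to \eqref{two}. So $i=0$.

Thus $D$ is an extension of a crystalline module of weight $-k$ by one of weight $0$, and is therefore semistable \cite[\S2.3]{BC2}. If it were not crystalline, the eigenvalue of $s$ would have valuation $(k-1)/2$. The slopes would then lie between $ek/(2p)-O(1)$ and $3ek/4+O(1)$, again contrary to \eqref{two}. Finally, if $V$ were reducible, $D_{\rm cris}(V)$ would contain an eigenvector with unit eigenvalue. Its slopes would be $O(1)$, which \eqref{two} also excludes.
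\end{proof}

\subsection{Variation of the exponent}

\begin{proposition}\label{local}
Let $Y\subset\fR$ be an affinoid subdomain which is a chart. Let $x\in Y$ be an integral algebraic point with Sen weights $0,-\lambda(x)$, where $\lambda(x)\in\Z_p$. If $x$ is generic, then $x\in\fC$.
\end{proposition}

\begin{proof}
We first note that $\cE^\Gamma$ contains no eigenvector $\eta$ of $\varphi$ at $x$. The determinant of $\eta$ would be constant. If it were zero, the kernel of $\eta$ would make $V$ trianguline. Otherwise the eigenvalue would be $\pm1$, and $V$ would be reducible or induced from the unramified quadratic extension.

Let $\cE'$ be $\cE$ with Frobenius $p^{-1}\varphi$. It is the Tate dual of $t\cE$, so $H^2(t\cE)=0$ and $H^1(\cE)\to H^1(\cE/t)$ is onto. Since $V$ is irreducible, $\fR$ is smooth at $x$. Since the Sen operator is not scalar, its determinant has nonzero differential on the deformations with fixed $\det V$. Consider the locus where $0$ is a Sen weight and the unramified part of $\det V$ is fixed. Near $x$ it is therefore a product $\mathbf D\times W$, where $\lambda$ is the coordinate on the disc $\mathbf D$ and $W$ is a polydisc. The tangent space of $W$ covers the image of $H^1(t\cE)$.

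Follow $x$. If $W\not\subset\bigcap Y_j$, some linear disc $W'\subset W$ through $x$ is not contained in $\bigcap Y_j$. By the maximum principle, neither is its Gauss point. Lemma~\ref{finite}(1) then gives a finite chart around $x$ in $\mathbf D\times W'$. Since $\ell_J/\mu_J\to\infty$, Proposition~\ref{approx} gives $x\in\fC$.

So assume $W\subset\bigcap Y_j$. We will reach a contradiction. By Lemma~\ref{rigid}(1) and connectedness, $\kappa_j$ varies by at most $p^{-40\ell_j}$ on $W$. Below, all sections are $\Delta$-invariant, and the implied constants do not depend on $j$.

\emph{Step 1: duality.} Let $\Omega$ run over the derivatives of $\nabla$ along a basis of the tangent space of $W$. For $\xi\in\cE(\cA)$, put $r_\xi(v)=\res\tr(\xi v)\,dt/t$. Suppose that $\nabla\xi$ and all $r_\xi(\Omega)$ are $O(\varepsilon)$, where $0\le\varepsilon\le\|\xi\|$. We claim that there is $\eta\in\cE(\cU)$ with
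\begin{equation}\label{eta}
\|\eta\|=O(\|\xi\|),\qquad(\gamma-1)\eta=O(\varepsilon),\qquad p^{-1}\varphi\eta-\eta=\varphi\xi+O(\varepsilon)\ \text{ on }\cA'.
\end{equation}

Consider the $1$-cochain of $\cE'$ with $\varphi$-component $\varphi\xi$ and $\gamma$-component $0$. Its coboundary is $O(\varepsilon)$ by (b). By (F3), it lies within $O(\varepsilon)$ of a cocycle. Pair this with a fixed cocycle of $t\cE$, whose restriction to $\Gamma$ we call $c$. Up to a constant factor, the result is $r_\xi(c(\gamma))+O(\varepsilon)$.

The derivative $\Omega_c$ of $c$ is a fixed combination of the $\Omega$ and an element of the image of $\nabla$. So $r_\xi(\Omega_c)=O(\varepsilon)$. For a fixed large $r$ and $b=p^r\log\chi(\gamma)$, we have
\[ \sum_{i<p^r}\gamma^ic(\gamma)=c(\gamma^{p^r})=\frac{\exp(b\nabla)-1}{\nabla}\,\Omega_c. \]
Applying $r_\xi$ gives $p^rr_\xi(c(\gamma))=b\,r_\xi(\Omega_c)+O(\varepsilon)=O(\varepsilon)$. By Tate duality, our class in $H^1(\cE')$ is $O(\varepsilon)$. The closed image property now gives \eqref{eta}.

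\emph{Step 2: finitely many resonances.} In this case the operator over $W$ becomes $\delta+A_\infty$. Its discriminant is constant and is not the square of a nonzero integer. Let $A^0$ be the traceless part of $A_\infty$. Then $\cE(\cA)^\Gamma$ is the centralizer of $A^0(x)$ in $\mathfrak{sl}_2$. Step~1 applies with $\varepsilon=0$ to every $\xi$ in this centralizer which is orthogonal to the derivatives of $A^0$.

If $A^0(x)\ne0$, take $\xi=A^0(x)$. Then $\cE(\cU)^\Gamma\ne0$, while the invariants on $\cA$ and $\cA'$ are lines. This produces an eigenvector of $\varphi$ in $\cE^\Gamma$, which is impossible.

If $A^0(x)=0$, the derivatives of $A^0$ form a linear space of nilpotent matrices, of dimension at most $1$. So $\cE(\cU)^\Gamma$ is a subalgebra of $\mathfrak{sl}_2$ of dimension at least $2$. It contains two members $\mathsf h,\mathsf e$ of a standard triple $\mathsf h,\mathsf e,\mathsf f$. The zeros of $\mathsf e$ form a finite $\Gamma$-stable set, so they are zeros of $t$. The two root line bundles of $\mathsf h$ are dual to each other, so $\mathsf f\in\cE(\cU)[1/t]$. Thus $\varphi$ acts on $\cE(\cU)[1/t]^\Gamma\simeq\mathfrak{sl}_2$ as a Lie algebra automorphism. It has a nilpotent eigenvector, so $V$ is trianguline, a contradiction.

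\emph{Step 3: infinitely many resonances.} Take a large $j$ such that step $j$ is resonant, at $n$ say, and write $\ell=\ell_j$. If step $j-1$ was not resonant, then $n>p^{\ell_{j-1}}$. If it was, then $|\kappa_j|\le p^{-18\ell_{j-1}}$, so $n\ge p^{9\ell_{j-1}}$. In both cases $n>\ell^2$. Hence $|\kappa_j-i^2|\ge p^{-2\ell}$ for $|i|\le\ell^2$. By the choice of the standard precisions, the change of basis $S$ up to stage $j$ satisfies $\|S^{\pm1}\|\le p^\ell$. So the old and new norms on $\cE(\cA)$ differ by a factor at most $p^{2\ell}$.

Let $\xi$ be the traceless part of $A_j(x)$, in the new basis. Its new norm lies between $p^{-\ell}$ and $p^\ell$. If $G,G_j$ are the old and new connection matrices and $\partial$ is a derivative along $W$, then
\[ \partial G_j=S^{-1}(\partial G)S+(\delta+\ad G_j)(S^{-1}\partial S). \]
Multiply by $\xi$ and take the constant term of the trace. Since $\tr(\xi\,\partial A_j)=\partial\kappa_j/4$, we see that Step~1 applies with $\varepsilon=p^{-40\ell}$.

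Let $\eta$ be as in \eqref{eta}, and put $\eta_0=\eta|_{\cA}$ and $\eta_1=\psi(\eta|_{\cA'})$. By (F2), $\eta|_{\cA'}=\varphi\eta_1+O(\varepsilon)$. In the new basis, $\eta_0$ and $\eta_1$ are $O(p^{5\ell})$, and their images under $\delta+\ad A_j$ are $O(p^{-38\ell})$. Formula \eqref{inverse} bounds their terms of index $0<|i|\le\ell^2$. The terms of larger index are negligible on a fixed smaller annulus. The operator $1-(\ad A_j)^2/\kappa_j$ projects the constant terms onto the line of $\xi$. On the smaller annulus we obtain
\[ \eta_0=b_0\xi+O(p^{-33\ell}),\qquad\eta_1=b_1\xi+O(p^{-33\ell}) \]
with scalars $b_0,b_1$. By \eqref{eta}, $b_0/p-b_1=1+O(p^{-32\ell})$, so $\max(|b_0|,|b_1|)\ge1/p$.

The derivative of $\det\eta$ is $O(p^{-37\ell})$, so $\det\eta$ is constant on the smaller $\cU$ up to that error. Comparing its values on $\cA$ and $\cA'$ gives $(b_0^2-b_1^2)\kappa_j=O(p^{-28\ell})$. Hence $b_1=\pm b_0+O(p^{-26\ell})$. In the old norm, both $(\varphi\mp1)\eta$ and $(\gamma-1)\eta$ are then $O(p^{-23\ell})$. There is no exact eigenvector, so (F3) gives $\eta=O(p^{-23\ell})$. This contradicts the lower bound on $b_0\xi$ and $b_1\xi$.
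\end{proof}

\part{Coordinates on the space of eigenforms}

\section{A finite covering}

\begin{proposition}\label{cover}
There are finitely many finite charts $Y\subset\cS$ whose images contain all non-ordinary eigenforms.
\end{proposition}

\begin{proof}
Let $Z$ be a smooth connected affinoid curve with a quasi-finite map to a fibre of $\lambda$ over $\Z_p$. Suppose it carries a rank two bundle with $G_p$-action having the given trace. Local frames give maps to $\fR$. We make the following observation.
\begin{enumerate}
\item[$(*)$] Let $x\in Z$ be a non-rigid point which maps to an integral point of a chart in $\fR$. If the annulus of a short segment ending at $x$ maps into that chart, then the annulus maps into $\fC$.
\end{enumerate}
Indeed, all points of the annulus are integral by Lemma~\ref{rigid}. Its generic algebraic points are dense by Lemma~\ref{generic}, and they lie in $\fC$ by Proposition~\ref{local}.

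We claim that no non-rigid point of a fibre of $\lambda$ over $\Z_p$ has its representation in $\fC$. By Lemma~\ref{generic}, the representations at such points are irreducible, so the claim does not depend on a frame. Suppose that $Z$ has a non-rigid point in $\fC$. The set of such points is closed along every path. By Proposition~\ref{chart} and $(*)$, it also continues a little further along every path. Hence all of $Z$ maps into $\fC$.

Every affinoid of a normalized component of the fibre has a finite cover carrying a bundle as above \cite[Lemma~7.8.11]{BC2}. So one counterexample to the claim would give a whole component on which every irreducible $V_x$ lies in $\fC$. By (P1) and Lemma~\ref{bounded}, that component would lie in an affinoid, which is impossible. This proves the claim.

Let $\Sigma\subset\cS$ be the closure of the set of points over non-ordinary eigenforms. These forms have irreducible crystalline $V_f$. By (P2) and Lemma~\ref{bounded}(1), $\Sigma$ is compact. On $\Sigma$ we have $\lambda\in\Z_p$, so the claim shows that all points of $\Sigma$ are rigid.

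Let $x\in\Sigma$. Lemma~\ref{framing} maps a neighbourhood of $x$ to $\fR$, and takes $x$ into $\fC$. By Proposition~\ref{chart}, an affinoid neighbourhood $Y$ of $x$ is a chart in which $x$ is integral. Suppose that a Shilov boundary point of the fibre of $Y$ through $x$ lay in $\bigcap Y_j$. It would be integral by Lemma~\ref{rigid}(1), and $(*)$ would contradict the claim. So Lemma~\ref{finite}(1) gives a finite chart around $x$. Compactness finishes the proof.
\end{proof}

Ordinary eigenforms need no separate treatment. Such a form has a $p$-stabilization of positive slope. The nearby points of large integral weight on the eigencurve are non-ordinary eigenforms of level $N$, by Coleman's classicality theorem. So every congruence class contains a non-ordinary form.

We include the $t_i$ among the generators measuring distance in a chart in $\cS$. Given a finite chart and a large $m$, we choose precisions $\ell_0,\dots,\ell_J$ with $100\ell_j\le\ell_{j+1}\le p^{\ell_j/2}$ and
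\begin{equation}\label{schedule}
m\mu_J\le\ell_J=O(m\omega(m)),\qquad\mu_J=O(\omega(m)),\qquad\ell_{J-1}=O(\log m).
\end{equation}
To do so, start from $\ell_J=C_1m\omega(m)$. Apply $\ell\mapsto\max(100\ell_0,\lceil2\log_p\ell\rceil)$ repeatedly, until the value is at most $p^{\ell_0/2}$, and call that value $\ell_1$. Then $J\le\log^*m+O(1)$, where the constant does not depend on $C_1$ once $m$ is large. Since $\mu_J\le2^J\mu_0$, a large integer $C_1$ gives \eqref{schedule}.

\section{The neighbourhood of a level-one eigenform}

\begin{lemma}
There is a level-one eigenform $f$ with coefficients in $\Q_p$, of some weight $k+1$, such that $0<v_p(a_p(f))<(k-1)/2$.
\end{lemma}

\begin{proof}
The level-one eigencurve is \'etale over weight space at the critical Eisenstein series of even weight $k_1\ge4$ exactly when $\zeta_p(k_1-1)\ne0$ \cite{BC1}. This holds for all but finitely many $k_1$. The family through such a point is defined over $\Q_p$ and has constant positive slope. Take a member of large weight.
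\end{proof}

Fix such an $f$. By Lemma~\ref{surface}, $\cX^0$ is smooth at $f$, and it carries a family of representations over $\Q_p$ near $f$. Choose a basis of $M$ specializing at $f$ to an eigenbasis of $D_{\rm cris}(V_f)$. The connection matrix then vanishes at $f$. Let $\kappa$ be the discriminant of its constant term.

\begin{lemma}\label{quadratic}
There are $\Q_p$-rational coordinates $l,h$ centred at $f$, with $l$ a constant multiple of $\lambda-k$, in which
\[ \kappa=(1-\theta)h^2+\theta l^2+(\text{terms of degree at least }3). \]
Here $0<|\theta|<1$, and $-\theta$ is a square in $\Q_p$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the derivative of $\nabla$ along a tangent vector $v$. View it as a meromorphic function with values in $\End D_{\rm cris}(V_f)$, and put $a=\res_{\cA}\Omega\,dt/t$. The derivative of the constant term of the connection is $a/(p-1)$.

Since $\varphi$ and $\nabla$ commute, $\varphi\Omega-\Omega$ lies in the image of $\nabla$. So the residue of $\Omega\,dt/t$ on $\cA'$ is $p\varphi(a)$. The residue theorem gives $(p\varphi-1)a=R$, where $R$ is the sum of the residues at the zeros of $t$ in $\cU$.

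Up to a nonzero rational factor and a power of $\varphi$, the matrix $R$ is the image of $v$ in
\[ H^1(G_p,B_{\rm dR}^+\otimes\ad V_f)\simeq\operatorname{Fil}^0\End D_{\rm cris}(V_f), \]
that is, its dual exponential. The kernel of this map is $H^1_g$, and the eigenvalues of the image are the derivatives $0,-d\lambda(v)$ of the Sen weights. By Lemma~\ref{surface}, taking the traceless part of $R$ therefore identifies the tangent space with the traceless matrices preserving a certain line. This line is not an eigenline of $\varphi$, because $V_f$ is irreducible.

In the eigenbasis, write the traceless part of $R$ as
\[ \frac{(p-1)^2}2\begin{pmatrix}h&b\\c&-h\end{pmatrix}. \]
Then $h^2+bc=l^2$, where $l$ is a nonzero rational multiple of $d\lambda(v)$. If $l=h=0$, the matrix is zero, since the preserved line is not an eigenline. So $l,h$ are coordinates.

Let $\alpha,\alpha'$ be the eigenvalues of $\varphi$, with $|\alpha|>|\alpha'|$, and put $r=\alpha/\alpha'$. Solving $(p\varphi-1)a=R$ shows that the quadratic part of $\kappa$ is $h^2+\theta bc$, where
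\[ \theta=\frac{(p-1)^2}{(pr-1)(p/r-1)}. \]
Finally, $pr=\alpha^2/p^{k-1}$ is a square of absolute value greater than $1$, because $k$ is odd. Hence $|\theta|<1$ and $-\theta$ is a square.
\end{proof}

\begin{proposition}\label{ball}
There is a finite chart of degree $2$ around $f$ with the following property. For large $m$, one can run the iteration without resonances up to the stage $J$ of \eqref{schedule}, so that $Y_J$ contains a ball $\mathbf B$ of radius $m^{-O(1)}$ about a $\Q_p$-point $x^*$, and:
\begin{enumerate}
\item[(1)] on $\mathbf B$ we have $|\kappa_J-\beta^2|<|\beta|^2$, for a nonzero $\beta\in\Z_p$ independent of $m$;
\item[(2)] every $\Q_p$-point of $\mathbf B$ lies within $p^{-m}$ of an eigenform;
\item[(3)] if $p\equiv1\pmod4$, then $\partial_h\kappa_J(x^*)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We remove the nonconstant terms of the connection matrix order by order in $(l,h)$, by integrating them on a slightly smaller annulus. After finitely many steps the matrix is $A+F$, with $F$ vanishing to order $300$ at $f$. The quadratic part of $\kappa$ is unchanged.

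Take a large integer $a$, put $\ell_0=2a$, and let $Y=\{|l|,|h|\le p^{-a}\}$. Conditions (a) and (b) hold as in Proposition~\ref{chart}. The function $\kappa/p^{2a}$ reduces to $(h/p^a)^2$, so $Y$ is a finite chart of degree $2$.

Put $\beta=p^{a+v_p(\theta)}/2$, and take $c_j=\beta^2$ for all $j$. For $n\le p^{\ell_j}$, the integer $4\beta^2-4n^2$ is nonzero and smaller than $p^{10\ell_j}$ in size. So no step is resonant, and all $\kappa_j$ are defined over $\Q_p$.

Consider the equation $\kappa_j=\beta^2$ together with a second equation, namely $\partial_h\kappa_j=0$ if $p\equiv1\pmod4$, and $l=0$ otherwise. For the quadratic form of Lemma~\ref{quadratic}, this system has the simple solution $(l,h)=(\beta/\sqrt\theta,0)$ in the first case, and $(0,\beta/\sqrt{1-\theta})$ in the second. Both are $\Q_p$-rational. For large $a$, Hensel's lemma gives a solution $x_0\in Y(\Q_p)$ for $j=0$, with Jacobian at least $p^{-\ell_0}$ in absolute value. Also, $\kappa_0$ is $1$-Lipschitz in $(l,h)$.

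Inductively, suppose that $x_j$ is a solution at stage $j$ and that $\kappa_j$ is $1$-Lipschitz on the ball of radius $p^{-10\ell_j}$ about $x_j$. This ball lies in $Y_{j+1}$, and $|\kappa_{j+1}-\kappa_j|\le p^{-80\ell_j}$ on it. Cauchy's estimates and Hensel's lemma give a solution $x_{j+1}$ within $p^{-60\ell_j}$ of $x_j$. The size of the Jacobian and the Lipschitz bound are preserved.

Take $x^*=x_J$, and let $\mathbf B$ have radius $p^{-10\ell_{J-1}}$. Then (1) and (3) hold. At a $\Q_p$-point of $\mathbf B$, the value of $\kappa_J$ is a square in $\Z_p$ by (1), so the point is integral at stage $J$. Now (2) follows from Proposition~\ref{approx} and (P2).
\end{proof}

\part{Applications}

In the remaining proofs we may assume that $m$ is large, since $\mathsf N(m)$ and $B(m)$ are nondecreasing.

\section{The number of strong eigensystems}

We use Oesterl\'e's theorem \cite{Oe}: if a closed subvariety of $\mathbf A^n_{\Q_p}$ has pure dimension $d$ and degree $\mathsf d$, then its $\Z_p$-points have at most $\mathsf d\,p^{dm}$ reductions modulo $p^m$.

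\begin{proof}[Proof of Theorem~\ref{main1}]
Near $f$, the distance defined by the $t_i$ is comparable to the distance in the coordinates $l,h$. So Proposition~\ref{ball}(2) gives $\mathsf N(m)\ge m^{-C}p^{2m}$.

For the upper bound, fix one of the charts of Proposition~\ref{cover} and the precisions \eqref{schedule}. By \eqref{crysint}, we can follow each non-ordinary eigenform in the chart to stage $J$. The resulting $Y_J$ depends only on the classes $c_j\bmod p^{10\ell_j}$ for $j<J$. So there are $m^{O(1)}$ possibilities for it.

Fix $Y_J$ and rescale its bidisc to the unit bidisc, with coordinates $y_1,y_2$. By \eqref{crysint} and Lemma~\ref{finite}(3), each of our eigenforms in $Y_J$ is within $p^{-m}$ of a point over $\Z_p^2$. It remains to count such points modulo $p^m$.

Each $t_i$ satisfies a monic equation of degree $\mu=O(\omega(m))$ with coefficients in $\Z_p\langle y_1,y_2\rangle$. On each of the $p^2$ residue classes in $\Z_p^2$, these coefficients agree modulo $p^{m\mu}$ with polynomials of degree at most $m\mu$. So each $t_i$ is within $p^{-m}$ of a root of a monic polynomial $Q_i(y,T)$ of total degree at most $(m+1)\mu$.

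Such a root lies in an extension $E_i$ of $\Q_p$ of degree at most $\mu$. By Krasner's lemma there are at most $\exp(O(\mu^3))=m^{O(1)}$ such fields. Fix $E_1,\dots,E_r$ and write the equations $Q_i(y,T_i)=0$ in integral bases of these fields. We obtain a complete intersection which is finite over $\mathbf A^2$, and so has pure dimension $2$. By B\'ezout's theorem, its degree is at most $((m+1)\mu)^{r\mu}$. Oesterl\'e's theorem bounds the number of its $\Z_p$-points modulo $p^m$ by $m^{O(\omega(m))}p^{2m}$.
\end{proof}

\section{Strong weight bounds}

\begin{proof}[Proof of Theorem~\ref{main2}]
Each congruence class contains a non-ordinary eigenform, which lies in one of the charts of Proposition~\ref{cover}. Follow it to the stage $J$ of \eqref{schedule}. It is integral there by \eqref{crysint}. Proposition~\ref{approx} and (P2) give an eigenform of level $N$ within distance $p^{-m}$, of weight at most $p^{31\ell_J}=p^{O(m\omega(m))}$.
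\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
Write $B=B(m)$, and use the chart of Proposition~\ref{ball}, with $x^*=(l^*,h^*)$. Let $s$ be the least integer with $p^{2s}\ge m^{C_2}B$, where $C_2$ is a large constant. If $s>m$, then $B>m^{-C_2}p^{2m}$ and we are done. So assume $s\le m$.

The $\Q_p$-points with $l=l^*$ and $|h-h^*|\le p^{-s}$ lie in $\mathbf B$. They represent $\gg p^{m-s}$ distinct strong eigensystems modulo $p^m$. Choose an eigenform of weight at most $B$ for each. These eigenforms lie in $\mathbf B$ and satisfy
\[ |l-l^*|\ll p^{-m},\qquad|h-h^*|\ll p^{-s}. \]
The first bound leaves $O(1+Bp^{-m})$ possible weights. We claim that each weight accounts for at most two classes.

Let $g$ be one of the chosen forms, and take an eigenvector of $\varphi$ in $D_{\rm cris}(V_g)$. Its slopes are $O(B)$ by Lemma~\ref{slope}. No step was resonant, so all changes of basis in the iteration are isometries. Hence the dominant index of this eigenvector at $|z|=1$ and stage $J$ is $O(B)$. The integer $\tau_J(g)$ is $O(B)$ as well. By Lemma~\ref{index}, there is an integer $n_g=O(B)$ with
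\[ |\kappa_J(g)-n_g^2|\le p^{-40\ell_J}. \]
We choose its sign so that $|n_g-\beta|<|\beta|$.

Let $g,g'$ have the same weight, and expand $\kappa_J$ at $x^*$. The terms involving only $l$ take the same value at $g$ and $g'$. The linear term in $h$ vanishes by Proposition~\ref{ball}(3). Since $\mathbf B$ has radius $m^{-O(1)}$, Cauchy's estimates give
\[ |\kappa_J(g)-\kappa_J(g')|\le m^{O(1)}p^{-2s}. \]
So the integer $n_g-n_{g'}$ has size $O(B)$ and $p$-adic absolute value at most $m^{O(1)}p^{-2s}$. For large $C_2$, it is zero.

Thus all chosen forms of one weight map, under $(\lambda,\kappa_J)$, to within $p^{-40\ell_J}$ of a single point. This map has degree $2$. By Lemma~\ref{finite}(3), each of these forms is within $p^{-m}$ of one of the at most two points in that fibre. This proves the claim.

We conclude that $p^{m-s}\ll1+Bp^{-m}$. Since $p^s\ll m^{C_2/2}B^{1/2}$, it follows that $p^{2m}\le m^{O(1)}B^{3/2}$, as required.
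\end{proof}

The factor $\omega(m)$ in Theorem~\ref{main2} allows for a doubling of the degree at every step. We do not know whether it can be removed. The hypothesis $p\equiv1\pmod4$ in Theorem~\ref{main3} is used only to make $\theta$ a square, so the case $p\equiv3\pmod4$ may behave differently.

\paragraph{Question.} Is $\log B(m)=O(m)$ for all $N$ and $p$? Does the bound $B(m)=O(p^m)$ hold in level one for $p=3$ and $p=7$?

\begin{thebibliography}{99}\small
\bibitem{BC1} J. Bella\"iche and G. Chenevier, \emph{Lissit\'e de la courbe de Hecke de $\GL_2$ aux points Eisenstein critiques}, J. Inst. Math. Jussieu 5 (2006).
\bibitem{BC2} J. Bella\"iche and G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
\bibitem{Be} L. Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. 148 (2002).
\bibitem{BB} L. Berger and C. Breuil, \emph{Sur quelques repr\'esentations potentiellement cristallines de $\GL_2(\Q_p)$}, Ast\'erisque 330 (2010).
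\bibitem{BGR} S. Bosch, U. G\"untzer and R. Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.
\bibitem{CE} F. Calegari and M. Emerton, \emph{The Hecke algebra $T_k$ has large index}, Math. Res. Lett. 11 (2004).
\bibitem{Co} P. Colmez, \emph{La s\'erie principale unitaire de $\GL_2(\Q_p)$: vecteurs localement analytiques}, in Automorphic forms and Galois representations, vol.~1, Cambridge Univ. Press, 2014.
\bibitem{CDP} P. Colmez, G. Dospinescu and V. Pa\v sk\=unas, \emph{The $p$-adic local Langlands correspondence for $\GL_2(\Q_p)$}, Camb. J. Math. 2 (2014).
\bibitem{Dw} B. Dwork, \emph{On exponents of $p$-adic differential modules}, J. Reine Angew. Math. 484 (1997).
\bibitem{DR} B. Dwork and P. Robba, \emph{Effective $p$-adic bounds for solutions of homogeneous linear differential equations}, Trans. Amer. Math. Soc. 259 (1980).
\bibitem{El} L. H. Eliasson, \emph{Floquet solutions for the $1$-dimensional quasi-periodic Schr\"odinger equation}, Comm. Math. Phys. 146 (1992).
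\bibitem{Em1} M. Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. 164 (2006).
\bibitem{Em2} M. Emerton, \emph{$p$-adic families of modular forms}, S\'eminaire Bourbaki, Ast\'erisque 339 (2011).
\bibitem{HY} X. Hou and J. You, \emph{Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems}, Invent. Math. 190 (2012).
\bibitem{Jo} N. Jochnowitz, \emph{Congruences between systems of eigenvalues of modular forms}, Trans. Amer. Math. Soc. 270 (1982).
\bibitem{KPX} K. Kedlaya, J. Pottharst and L. Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).
\bibitem{KRW} I. Kiming, N. Rustom and G. Wiese, \emph{On certain finiteness questions in the arithmetic of modular forms}, J. London Math. Soc. 94 (2016).
\bibitem{Li} R. Liu, \emph{Cohomology and duality for $(\varphi,\Gamma)$-modules over the Robba ring}, Int. Math. Res. Not. (2008).
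\bibitem{LXZ} R. Liu, B. Xie and Y. Zhang, \emph{Locally analytic vectors of unitary principal series of $\GL_2(\Q_p)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).
\bibitem{NT} J. Newton and J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
\bibitem{Oe} J. Oesterl\'e, \emph{R\'eduction modulo $p^n$ des sous-ensembles analytiques ferm\'es de $\Z_p^N$}, Invent. Math. 66 (1982).
\bibitem{Pa} L. Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi 10 (2022).
\bibitem{PT} V. Pa\v sk\=unas and S.-N. Tung, \emph{Finiteness properties of the category of mod $p$ representations of $\GL_2(\Q_p)$}, Forum Math. Sigma 9 (2021).
\bibitem{Ru} N. Rustom, \emph{Prime-power congruences for level-one eigenforms}, arXiv preprint, September 2026.
\end{thebibliography}

\end{document}
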